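# Relative Error Hierarchically Semiseparable Approximation

Claude

*Autonomous unpublished manuscript*

## Abstract

Hierarchically semiseparable (HSS) matrices are a standard compressed format in scientific computing. Given an arbitrary $N\times N$ matrix $A$, we seek an HSS matrix $B$ of rank $k$ with $\|A-B\|_F^2\le(1+\epsilon)\mathrm{OPT}$, where $\mathrm{OPT}$ is the error of the best HSS matrix of the same rank. The best published ratio in polynomial time is $O(\log(N/k))$, and to our knowledge no constant ratio was known for any fixed $k$. We obtain ratio $1+\epsilon$ with no increase in rank.

1. On a balanced cluster tree, our algorithm takes $\mathrm{nnz}(A)\,\mathrm{poly}(k/\epsilon)+2^{\widetilde O(k^2/\epsilon^4)}N^{1+\nu}$ time for any fixed $\nu>0$. On an arbitrary tree it takes polynomial time for fixed $k$ and $\epsilon$.
2. On the usual bisection tree, $O(k\epsilon^{-8}\log^4N)$ products with $A$ and $A^\top$ suffice.

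The same method gives a relative error approximation scheme for tensor trains and binary tree tensor networks of fixed rank and unbounded order. One step of our analysis resembles the iterative existential argument of Song, Woodruff and Zhong, with a whole tree of factors in place of a constant number.

## 1 Introduction

Many dense matrices arising from integral equations and elliptic problems have numerically low rank away from the diagonal. The HSS format [CDG+06, XCGL10] exploits this structure. Fix a *cluster tree*, that is, a rooted binary tree of depth $h\ge 1$ whose leaves partition $[N]$. Let $I_v$ be the set of indices below a node $v$. A matrix $B$ lies in $\mathrm{HSS}(k)$ if

$$\operatorname{rank}B[I_v,I_v^c]\le k\quad\text{and}\quad\operatorname{rank}B[I_v^c,I_v]\le k\qquad\text{for every non-root }v.$$

With leaves of size $O(k)$, such a matrix has $O(Nk)$ parameters, and linear systems in it can be solved in $O(Nk^2)$ time.

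Practical constructions work up the tree and truncate greedily, using either the SVD [XCGL10] or random sketches [Mar11, LM24]. The first guarantee against the optimum is recent: Amsel et al. [ACK+25] bound the squared error by $O(\log(N/k))\cdot\mathrm{OPT}$. For the simpler HODLR format, whose blocks are independent of each other, ratio $1+\epsilon$ is available even from matrix-vector products [CKH+25]. For HSS matrices, no such algorithm was known for

$$\|A-B\|_F^2\le(1+\epsilon)\,\mathrm{OPT},\qquad B\in\mathrm{HSS}(k),\qquad \mathrm{OPT}=\min_{B'\in\mathrm{HSS}(k)}\|A-B'\|_F^2. \tag{1}$$

The difficulty is that the bases are nested. The basis chosen at a node restricts the bases of all its ancestors, so the best local choice can be a poor global one.

Tree tensor networks have the same difficulty. Sequential truncation gives a ratio linear in the number of nodes [Ose11, Gra10]. Whether polynomial time allows a better ratio is Problem 6.1 in the Simons workshop list [ABB+26], which also notes the connection to HSS matrices. We show that, for every fixed rank, every ratio above one is achievable for HSS matrices and for binary tree networks.

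### 1.1 Our Results

We count operations on real numbers and allow exact singular value decompositions. Throughout, $k\ge1$ and $0<\epsilon<1$.

**Theorem 1.1** (A version of Theorem C.1). *For any matrix $A$ and any cluster tree of depth $h$, a matrix $B$ satisfying (1) can be computed with probability $9/10$ in time*

$$\mathrm{nnz}(A)\,\mathrm{poly}(k/\epsilon)+N\cdot(2hk/\epsilon)^{O(k^2/\epsilon^4)}.$$

*If $h=O(\log N)$, the second term is at most $2^{\widetilde O(k^2/\epsilon^4)}N^{1+\nu}$ for every fixed $\nu>0$.*

On balanced trees, the algorithm is therefore fixed-parameter tractable in $k$ and $1/\epsilon$. The running time does not depend on $\|A\|_F^2/\mathrm{OPT}$. A path-like tree with singleton leaves gives the quasiseparable matrices of order $k$, so these also have a polynomial-time approximation scheme.

In many applications, $A$ can only be applied to vectors.

**Theorem 1.2** (A version of Theorem D.2). *On the bisection tree with leaves of size at most $2k$, guarantee (1) can be achieved with $O(k\epsilon^{-8}\log^4N)$ products with $A$ and $A^\top$.*

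Our lemmas also apply to tensors with many modes.

**Theorem 1.3** (A version of Theorem E.1). *Given an order-$q$ tensor with modes of size $n$, presented as a tensor train or binary tree network of rank $R$, a $(1+\epsilon)$-approximation with prescribed ranks at most $k$ can be computed in $\mathrm{poly}(q,n,R)+(2qk/\epsilon)^{\mathrm{poly}(k/\epsilon)}$ time.*

The case $q=3$, $k=1$ is best rank-one approximation. There a superpolynomial dependence on $1/\epsilon$ is necessary under the Exponential Time Hypothesis [SWZ17]. We prove no lower bound for HSS matrices, and we do not resolve either problem in time polynomial in $k$.

### 1.2 Our Techniques

One step of our analysis resembles the iterative existential argument of Song, Woodruff and Zhong [SWZ17]. They fix an unknown optimal factorization and regard one factor as the solution of a regression against the others. Although that regression cannot be written down, a sketch shows that a nearly optimal replacement lies in a small known family. They make the replacement, move to the next factor, and finally search the few parameters that remain.

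An HSS matrix has two factors at every node of its tree. This creates three problems.

**The dimension grows with the depth.** An entry of $A$ lies in up to $h$ block rows. A direct use of the argument charges its error at every level, so the search spaces have dimension at least linear in $h$. Exhaustive search is exponential in this dimension.

We use the sketched regression only on disjoint blocks, where nothing is charged twice. We then pass through the block rows and columns, subtracting a common amount from their squared singular values as in Frequent Directions [Lib13]. Each step is charged only for the mass it removes. The result has HSS rank $K=O(k/\epsilon^2)$, whatever the depth, and it can stand in for $A$ against all rank-$k$ solutions.

**There are too many factors to search jointly.** We give each node a table of partial solutions. We prove that the tables suffice by an existential argument: starting from the unknown optimum, we replace its subtrees by table entries, one level at a time. As in [SWZ17], each replacement is analyzed against the unknown factors above it, and the next step starts from the modified solution.

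**The tables must be accurate relative to $\mathrm{OPT}$.** A uniform net of bases gives an error proportional to $\|A\|_F$. We instead index a partial solution by the Gram matrix of what its basis *discards*. This matrix has order at most $K$, and its trace is bounded by the cost. The traces on one level add up to at most twice the cost, so a relative precision of $(\epsilon/h)^2$ suffices at each node. On a balanced tree, the tables then have polylogarithmic size for fixed $k$ and $\epsilon$.

### 1.3 Comparison to [CC26] and [MWZ24]

The closest work in method is that of Cedillo Vayson de Pradenne and Cotler [CC26] on learning matrix product states and tree tensor networks. Their *comparator-dual compression* reduces a normalized target to bond dimension $O(k/\eta^2)$, independently of the number of sites. They then optimize over states of bond dimension $k$. The plan of compressing to a size-independent rank before optimizing is theirs, and Lemma C.3 is a relative error counterpart of their compression.

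Their accuracy $\eta$ is additive. It does not give ratio $1+\epsilon$ in polynomial time when the optimal error is small compared with the norm of the target. We need relative error in both the compression and the search. Dynamic programming over nets of matrix product states goes back to [SC10, AAI10].

Mahankali, Woodruff and Zhang [MWZ24] obtain relative error for tensor trains, but either the output rank grows with $q$ or $q$ is treated as a fixed parameter. Theorem 1.3 needs neither concession.

### 1.4 An Algorithm and a Roadmap

> **Algorithm 1** $\text{HSSApprox}(A,k,\epsilon)$
> 1. Set $\eta=\epsilon/401$, $K=\lceil2k/\eta^2\rceil$ and $r=k+K$.
> 2. Sketch each sibling block of $A$ down to rank $r$, obtaining $H$ (Lemma C.2).
> 3. Shrink the block rows and columns of $H$, obtaining $X\in\mathrm{HSS}(K)$ (Lemma C.3).
> 4. Run Algorithm 2 on $X$ with accuracy $\alpha=\eta$, and return its output.

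**Roadmap.** Section A fixes notation and Section B collects tools. Section C proves Theorem 1.1. Section D treats matrix-vector products, and Section E treats tensors.

## A Notation

We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_*$ for the Frobenius, spectral and nuclear norms. Let $\mathrm{tail}_j(M)=\sum_{i>j}\sigma_i(M)^2$. A matrix is *orthonormal* if its columns are. Matrices with no columns are allowed.

Every internal node of a tree has exactly two children. For an ordered pair of siblings $(a,b)$, the *sibling block* of $X$ is $X_{ab}=X[I_a,I_b]$. These blocks and the diagonal blocks of the leaves partition the entries. For non-root $v$, put

$$\mathrm{Row}_v(X)=X[I_v,I_v^c],\qquad\mathrm{Col}_v(X)=X[I_v^c,I_v]^\top.$$

**Definition A.1** (Ordered views). A *view* arranges a fixed subset of the entries of an array $X$ as a matrix $X_{(t)}$. For a square matrix $F$, let $\Phi_{t,F}$ replace $X_{(t)}$ by $FX_{(t)}$ and leave all other entries unchanged.

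Views $1,\dots,m$ are *ordered* if, whenever $s<t$ and $\|F\|_2\le1$, there are matrices $L,R$ of spectral norm at most one with
$$(\Phi_{s,F}X)_{(t)}=LX_{(t)}R\quad\text{for all }X.$$

Given integers $1\le r_t\le k$, define
$$\mathcal B=\{B:\operatorname{rank}B_{(t)}\le r_t\text{ for all }t\},\qquad e(X)=\min_{B\in\mathcal B}\|X-B\|.$$
The minimum exists because $\mathcal B$ is closed.

**Fact A.2.** *The views $\mathrm{Row}_v$ and $\mathrm{Col}_v$ are ordered if every node is listed after its descendants. With all $r_t=k$, we have $\mathcal B=\mathrm{HSS}(k)$.*

*Proof.* Apply $F$ to $\mathrm{Row}_u$, where $u$ is not a proper ancestor of $v$. If $I_u\subseteq I_v$, then $\mathrm{Row}_v$ is multiplied on the left by $\mathrm{diag}(F,I)$ and $\mathrm{Col}_v$ is unchanged. If $I_u\cap I_v=\emptyset$, then $\mathrm{Row}_v$ is unchanged and $\mathrm{Col}_v$ is multiplied on the right by $\mathrm{diag}(F^\top,I)$. Applying $F$ to $\mathrm{Col}_u$ is symmetric. ∎

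## B Preliminaries

### B.1 Gaussian sketches for regression

**Lemma B.1.** *Let $G$ be a standard Gaussian matrix with $p\ge r+2$ columns. Let $M'$ be the best approximation to $M$ that has rank at most $r$ and columns in the span of $MG$. Then*
$$\mathbb E\|M-M'\|^2\le\Big(1+\frac r{p-r-1}\Big)\mathrm{tail}_r(M).$$

*Proof.* If $\operatorname{rank}M\le r$, then $M'=M$ almost surely. Otherwise let the rows of $Z$ be the top $r$ right singular vectors of $M$, and put $M_\perp=M(I-Z^\top Z)$.

The sketched regression against $Z$ has solution $\widehat U=MG(ZG)^\dagger$, and $\widehat UZ$ is a feasible choice for $M'$. Its squared error is $\|M_\perp\|^2+\|M_\perp G(ZG)^\dagger\|^2$. The matrices $M_\perp G$ and $ZG$ are independent, and $\mathbb E\|(ZG)^\dagger\|^2=r/(p-r-1)$ [HMT11, Section 10]. The bound follows. ∎

### B.2 Aligning two matrices

**Lemma B.2.** *If $P$ and $P'$ have the same dimensions, some orthogonal matrix $O$ satisfies $\|P-OP'\|^2\le\|P^\top P-P'^\top P'\|_*$.*

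*Proof.* Put $\rho=P^\top P$ and $\rho'=P'^\top P'$. The minimum over $O$ equals $\operatorname{tr}\rho+\operatorname{tr}\rho'-2\|P'P^\top\|_*$. By polar decomposition,
$$\|P'P^\top\|_*=\|\rho'^{1/2}\rho^{1/2}\|_*\ge\operatorname{tr}(\rho'^{1/2}\rho^{1/2}).$$
So the minimum is at most $\|\rho^{1/2}-\rho'^{1/2}\|^2$. The Powers–Størmer inequality [PS70] states that this is at most $\|\rho-\rho'\|_*$ for positive semidefinite $\rho,\rho'$. ∎

### B.3 Proxies

**Definition B.3.** An array $\widetilde X$ is an *$\eta$-proxy* for $X$ if $\|X-\widetilde X\|\le2e(X)$ and

$$|\langle X-\widetilde X,B-B'\rangle|\le2\eta\,e(X)\,\|B-B'\|\qquad\text{for all }B,B'\in\mathcal B.$$

**Lemma B.4.** *Let $\widetilde X$ be an $\eta$-proxy for $X$, and let $0\le\alpha\le1$. If $B\in\mathcal B$ satisfies $\|\widetilde X-B\|^2\le(1+\alpha)e(\widetilde X)^2$, then $\|X-B\|^2\le(1+9\alpha+32\eta)e(X)^2$.*

*Proof.* Let $B^*$ be optimal for $X$, and write $e=e(X)$. Then $e(\widetilde X)\le\|\widetilde X-B^*\|\le3e$, so $\|B-B^*\|\le(3\sqrt2+3)e\le8e$. Hence

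$$\|X-B\|^2-e^2=\|\widetilde X-B\|^2-\|\widetilde X-B^*\|^2-2\langle X-\widetilde X,B-B^*\rangle\le9\alpha e^2+32\eta e^2.\qquad∎$$

## C Frobenius Norm for Arbitrary Matrices

Section C.1 derives the main theorem from three reductions. Section C.2 sketches the input, Section C.3 makes its rank independent of the depth, and Section C.4 solves the resulting problem. The parameters $\eta,K,r$ are those of Algorithm 1.

### C.1 $(1+\epsilon)$-approximate HSS approximation

**Theorem C.1.** *Algorithm 1 outputs $B\in\mathrm{HSS}(k)$, represented by nested bases. With probability at least $9/10$, it satisfies $\|A-B\|^2\le(1+\epsilon)\mathrm{OPT}$. The running time is as stated in Theorem 1.1.*

*Proof.* By Lemma C.2, with probability at least $9/10$ the matrix $H$ is an $\eta$-proxy for $A$. By Lemma C.3, $X$ is an $\eta$-proxy for $H$ and lies in $\mathrm{HSS}(K)$. Theorem C.8 gives a $(1+\eta)$-approximation for $X$.

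By Lemma B.4, this is a $(1+41\eta)$-approximation for $H$. A second application shows that its ratio for $A$ is at most $1+9\cdot41\eta+32\eta=1+\epsilon$.

**Running time.** Steps 2 and 3 take $\mathrm{nnz}(A)\,\mathrm{poly}(k/\epsilon)+N\,\mathrm{poly}(h,k/\epsilon)$ time. Step 4 takes $N(2hk/\epsilon)^{O(K^2)}$ time.

For all $a,c>0$ we have $h^c\le(c/a)^c\exp(ah)$. If $h=O(\log N)$, take $c=O(K^2)$ and choose a constant $a$ with $\exp(ah)\le N^\nu$. ∎

Using exact SVDs in Step 2 makes the algorithm deterministic, at an additional cost of $O(N^3)$.

### C.2 Input sparsity reduction

**Lemma C.2.** *Suppose that every sibling block of $H$ has rank at most $r$, and that*

$$\|A-H\|^2\le\sum_{(a,b)}\mathrm{tail}_r(A_{ab})+\eta^2\,\mathrm{OPT}. \tag{2}$$

*Then $H$ is an $\eta$-proxy for $A$. With probability at least $9/10$, such an $H$ can be computed, with factored sibling blocks, in $(\mathrm{nnz}(A)+Nh)\,\mathrm{poly}(k/\epsilon)$ time.*

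*Proof.* The sibling blocks of any matrix in $\mathrm{HSS}(k)$ have rank at most $k$. Therefore $\sum_{(a,b)}\mathrm{tail}_k(A_{ab})\le\mathrm{OPT}$. In particular, (2) gives $\|A-H\|^2\le4\,\mathrm{OPT}$.

Form $E$ from $A-H$ by replacing each sibling block with its best rank-$2k$ approximation and keeping the leaf diagonal blocks. Since $H_{ab}+E_{ab}$ has rank at most $r+2k$,

$$\begin{aligned}\|E\|^2&\le\|A-H\|^2-\sum_{(a,b)}\mathrm{tail}_{r+2k}(A_{ab})\\&\le\eta^2\mathrm{OPT}+2k\sum_{(a,b)}\sigma_{r+1}(A_{ab})^2\;\le\;2\eta^2\mathrm{OPT}.\end{aligned}$$

The last step uses $K\sigma_{r+1}(A_{ab})^2\le\mathrm{tail}_k(A_{ab})$.

For $B,B'\in\mathrm{HSS}(k)$, the sibling blocks of $B-B'$ have rank at most $2k$. Von Neumann's trace inequality on each block, followed by Cauchy–Schwarz, gives
$$|\langle A-H,B-B'\rangle|\le\|E\|\,\|B-B'\|.$$
Thus $H$ is an $\eta$-proxy.

To construct $H$, copy the leaf diagonal blocks. Apply Lemma B.1 to every sibling block, with $p=r+1+\lceil10r/\eta^2\rceil$. The quantity $\|A-H\|^2-\sum\mathrm{tail}_r(A_{ab})$ is nonnegative and has expectation at most $\eta^2\mathrm{OPT}/10$. Markov's inequality gives (2).

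**Running time.** For a block $M$, compute an orthonormal basis $Q$ of the span of $MG$, and truncate the SVD of $Q^\top M$. The blocks are disjoint, and their side lengths sum to $O(Nh)$. ∎

### C.3 Making the rank independent of the depth

**Lemma C.3.** *For any ordered views and any array $X$, the procedure below produces an $\eta$-proxy $\widetilde X$ whose views all have rank at most $K$. For the HSS views, if the sibling blocks of $X$ are given in factored form with rank at most $r$, it takes $N\,\mathrm{poly}(h,K)$ time and returns $\widetilde X$ in the same form.*

*Proof.* Start with $X^0=X$. At step $t$, let $M$ be view $t$ of $X^{t-1}$, with singular values $\sigma_i$ and left singular vectors $u_i$. Put

$$\lambda_t=\sigma_{K+1}^2,\qquad F_t=\sum_{i:\,\sigma_i^2>\lambda_t}\sqrt{1-\lambda_t/\sigma_i^2}\;u_iu_i^\top,\qquad\Phi_t=\Phi_{t,F_t},\qquad X^t=\Phi_tX^{t-1}.$$

Finally, apply the same maps in reverse order: $\widetilde X=\Phi_1\cdots\Phi_mX^m$.

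**Ranks.** In the reverse pass, view $t$ has rank at most $\operatorname{rank}F_t\le K$ just after $\Phi_t$ is applied. Since the views are ordered, the remaining maps $\Phi_s$ with $s<t$ cannot increase that rank.

**The removed mass.** For any array $Y$, define
$$Y^t=\Phi_t\cdots\Phi_1Y,\qquad Y^{[t]}=(I-F_t^2)^{1/2}(Y^{t-1})_{(t)}.$$
Telescoping gives, for all $Y$ and $Y'$,
$$\langle Y,Y'\rangle=\langle Y^m,Y'^m\rangle+\sum_t\langle Y^{[t]},Y'^{[t]}\rangle.$$
Put $|Y|^2=\sum_t\|Y^{[t]}\|^2$. This defines a seminorm with $|Y|\le\|Y\|$. Let $\mu=|X|$. Each $\Phi_t$ is self-adjoint, so

$$\langle X-\widetilde X,Y\rangle=\sum_t\langle X^{[t]},Y^{[t]}\rangle. \tag{3}$$

In particular, $\|X-\widetilde X\|\le\mu$.

The squared singular values of $X^{[t]}$ are $\min(\sigma_i^2,\lambda_t)$. Therefore $\|X^{[t]}\|_2^2\le\lambda_t$ and $K\lambda_t\le\|X^{[t]}\|^2$.

Suppose that all views of $Y$ have rank at most $2k$. Since the views are ordered, each $Y^{[t]}$ also has rank at most $2k$. Hence

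$$\Big|\sum_t\langle X^{[t]},Y^{[t]}\rangle\Big|\le\sum_t\sqrt{2k\lambda_t}\,\|Y^{[t]}\|\le\sqrt{2k/K}\;\mu\,|Y|\le\eta\mu|Y|. \tag{4}$$

Now let $B^*$ be optimal for $X$, and write $e=e(X)$. We have $|X-B^*|\le e$ and $|B^*|\le\mu+e$. By (4),

$$\mu^2=\sum_t\langle X^{[t]},(B^*)^{[t]}\rangle+\sum_t\langle X^{[t]},(X-B^*)^{[t]}\rangle\le\eta\mu(\mu+e)+\mu e.$$

Thus $\mu\le e(1+\eta)/(1-\eta)\le2e$. Taking $Y=B-B'$ in (3) and (4) proves that $\widetilde X$ is an $\eta$-proxy.

**Running time.** For a node $w$ with sibling $w'$, store $X_{ww'}=L_wR_w^\top$ together with the Gram matrices of both factors. Then

$$\mathrm{Row}_v(X)\mathrm{Row}_v(X)^\top=\sum_wL_w[I_v]\,(R_w^\top R_w)\,L_w[I_v]^\top.$$

Here $w$ ranges over $v$ and its non-root ancestors, and $L_w[I_v]$ consists of the rows indexed by $I_v$. So $F_t$ is obtained, in factored form, from the SVD of a matrix of size at most $|I_v|\times hr$.

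Applying $\Phi_t$ changes only the rows $L_w[I_v]$. These rows and the Gram matrices can be updated in $|I_v|\,\mathrm{poly}(h,K)$ time. Column views are symmetric, and $\sum_v|I_v|\le N(h+1)$. ∎

We will also need a rough estimate of the optimum.

**Corollary C.4.** *Let $\omega=\max_t\mathrm{tail}_{r_t}(X_{(t)})$. Then $\omega\le e(X)^2\le(k+1)m\omega$.*

*Proof.* The lower bound is the Eckart–Young theorem. For the upper bound, run the procedure above with $r_t$ in place of $K$ at step $t$. Then $\widetilde X\in\mathcal B$, so $e(X)\le\mu$ by (3).

At step $t$ we have $\|X^{[t]}\|^2\le r_t\lambda_t+\mathrm{tail}_{r_t}(M)\le(k+1)\mathrm{tail}_{r_t}(M)$. Earlier steps multiply view $t$ by contractions, so $\mathrm{tail}_{r_t}(M)\le\omega$. Sum over $t$. ∎

### C.4 Solving small problems

In this section $X\in\mathrm{HSS}(K)$ is given with factored sibling blocks, and $e=e(X)$. We copy its leaf diagonal blocks to the output and treat them as zero from now on. If $\omega=0$, then $X\in\mathrm{HSS}(k)$ and the bases of its own views give an exact solution. We therefore assume $\omega>0$.

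#### C.4.1 Definitions

A *row frame* assigns to every non-root node an orthonormal matrix $U_v=J_vZ_v$, as follows.

- At a leaf, $J_v$ is a fixed orthonormal basis of the column space of $\mathrm{Row}_v(X)$.
- At a node with children $a,b$, we set $J_v=\mathrm{diag}(U_a,U_b)$.
- If $J_v$ has $d_v$ columns, the *coefficient matrix* $Z_v$ is any orthonormal $d_v\times\min(k,d_v)$ matrix.

The numbers $d_v$ do not depend on the choices made, and $d_v\le K$. A *column frame* $V_v=\bar J_v\bar Z_v$ is defined in the same way from the column views.

A *solution* is a pair of frames. It defines a matrix $B$ by
$$B_{ab}=U_aU_a^\top X_{ab}V_bV_b^\top,$$
and its *cost* is $\|X-B\|^2$.

**Lemma C.5.** *Every solution gives a matrix in $\mathrm{HSS}(k)$, and some solution has cost $e^2$.*

*Proof.* If $w$ is an ancestor of $v$, the restriction to $I_v$ of a vector in the range of $U_w$ lies in the range of $U_v$. Hence all columns of $\mathrm{Row}_v(B)$ lie in the range of $U_v$. Column views are symmetric.

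Conversely, let $B^*$ be optimal. At each leaf, multiply its row view by $J_vJ_v^\top$ and its column view by $\bar J_v\bar J_v^\top$. These operations are orthogonal projections that fix $X$. By the proof of Fact A.2, they increase no view rank. So $B^*$ remains optimal.

The column space of $\mathrm{Row}_v(B^*)$ lies in the direct sum of the corresponding spaces at the children of $v$. Working upward, enlarge it to dimension $\min(k,d_v)$ inside the range of $J_v$. Do the same for the column views. The resulting matrix $B$ is the orthogonal projection of $X$ onto a subspace that contains $B^*$. ∎

Use the compact SVD to write $\mathrm{Row}_v(X)=S_v\Omega_v$, where $S_v$ has at most $K$ columns and $\Omega_v$ has orthonormal rows. Define $\bar S_v$ similarly from $\mathrm{Col}_v(X)$. The matrices $S_v,\bar S_v$ and the number $\omega$ can be computed as in Lemma C.3.

A *partial solution at $v$* specifies both frames at $v$ and all its descendants. Its *inner cost* $c_v$ is the squared error on the sibling blocks inside $I_v\times I_v$. This does not depend on $Z_v$ or $\bar Z_v$. Its *deficits* and its *loss* are

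$$W_v=S_v^\top(I-U_vU_v^\top)S_v,\qquad\bar W_v=\bar S_v^\top(I-V_vV_v^\top)\bar S_v,\qquad\ell_v=\operatorname{tr}W_v+\operatorname{tr}\bar W_v.$$

#### C.4.2 Replacing one level

**Lemma C.6.** *Fix a solution of cost $\gamma$ and a depth $j\ge1$. Then $\sum_{v\text{ at depth }j}\ell_v\le2\gamma$.*

*Suppose that at each node $v$ of depth $j$ we are given another partial solution, with inner cost $c'_v\le c_v$ and deficits $W'_v,\bar W'_v$. Put*
$$\delta=\sum_{v\text{ at depth }j}\big(\|W_v-W'_v\|_*+\|\bar W_v-\bar W'_v\|_*\big).$$
*Then some solution contains all the new partial solutions and has cost at most $(\sqrt\gamma+\sqrt{3\delta})^2$.*

*Proof.* Let $\mathcal C$ consist of the nodes at depth $j$ and the leaves at smaller depth. The latter will keep their partial solutions. The sets $I_v$, for $v\in\mathcal C$, partition $[N]$.

Put $\mathbf U=\mathrm{diag}(U_v)_{v\in\mathcal C}$ and $\mathbf V=\mathrm{diag}(V_v)_{v\in\mathcal C}$. Let $X^\circ$ be $X$ with the blocks $I_v\times I_v$, $v\in\mathcal C$, set to zero.

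If $a$ is in or above $\mathcal C$, then $U_a$ is the corresponding diagonal part of $\mathbf U$ times an orthonormal matrix. That matrix depends only on the coefficient matrices above $\mathcal C$. The same holds for $V_a$. Consequently, outside the zeroed blocks,
$$B=\mathbf U\,\mathcal P(\mathbf U^\top X^\circ\mathbf V)\,\mathbf V^\top,$$
where $\mathcal P$ is an orthogonal projection on matrices that depends only on those coefficients. By the Pythagorean theorem,

$$\gamma=\sum_{v\in\mathcal C}c_v+\underbrace{\|X^\circ-\mathbf U\mathbf U^\top X^\circ\mathbf V\mathbf V^\top\|^2}_{T_1}+\underbrace{\|(I-\mathcal P)(\mathbf U^\top X^\circ\mathbf V)\|^2}_{T_2}. \tag{5}$$

The losses over $\mathcal C$ sum to $\|(I-\mathbf U\mathbf U^\top)X^\circ\|^2+\|X^\circ(I-\mathbf V\mathbf V^\top)\|^2$. Each term is at most $T_1$, which proves the first claim.

We first replace the row bases. By Lemma B.2, there are orthogonal matrices $O_v$ such that $\widehat U_v=U'_vO_v$ satisfies
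$$\|(U_v-\widehat U_v)^\top S_v\|^2\le\|W_v-W'_v\|_*.$$
Substitute $\widehat U_v$ for $U_v$, keeping $\mathcal P$ fixed. Let $\delta_1=\sum_v\|W_v-W'_v\|_*$.

The rows of $X^\circ$ indexed by $I_v$ equal $S_v\Omega_v$, where $\Omega_v$ is padded with zero columns. Hence $\mathbf U^\top X^\circ\mathbf V$ changes by at most $\sqrt{\delta_1}$ in norm, and so does $\sqrt{T_2}$. Moreover,

$$T_1=\|X^\circ(I-\mathbf V\mathbf V^\top)\|^2+\sum_{v\in\mathcal C}\operatorname{tr}\big(W_v\,\Omega_v\mathbf V\mathbf V^\top\Omega_v^\top\big).$$

Each $\Omega_v\mathbf V\mathbf V^\top\Omega_v^\top$ has spectral norm at most one, so $T_1$ changes by at most $\delta_1$.

Now replace the column bases in the same way, with $\delta_2=\delta-\delta_1$. In total, $T_1$ grows by at most $\delta$, and $\sqrt{T_2}$ grows by at most $\sqrt{\delta_1}+\sqrt{\delta_2}\le\sqrt{2\delta}$. The inner costs do not grow. By (5), the new cost is at most
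$$\gamma+2\sqrt{2\delta\gamma}+3\delta\le(\sqrt\gamma+\sqrt{3\delta})^2.$$

Finally, absorb each rotation into the coefficient matrix of the parent of $v$. If the parent is the root, simply omit the rotation. This does not change $B$, and the solution now contains the given partial solutions exactly. ∎

#### C.4.3 A net at the scale of the loss

**Lemma C.7.** *Let $M$ have $d$ rows, and let $k'\le d$, $s>0$ and $0<\xi\le1/2$. One can construct a set $\mathcal N(M,s)$ of $(2d/\xi)^{O(d^2)}$ orthonormal $d\times k'$ matrices with the following property. For every orthonormal $d\times k'$ matrix $Z$ with $\|(I-ZZ^\top)M\|^2\le s$, some $Z'\in\mathcal N(M,s)$ satisfies*
$$\|M^\top(ZZ^\top-Z'Z'^\top)M\|_*\le\xi s.$$

*Proof.* If $k'=d$, use the identity alone. Otherwise rotate coordinates so that $MM^\top=\mathrm{diag}(\sigma_i^2)$.

Let $Y$ be an orthonormal basis of the complement of the range of $Z$. Since $\|M^\top Y\|^2\le s$, row $i$ of $Y$ has norm at most $w_i=\min(1,\sqrt s/\sigma_i)$. Here $w_i=1$ if $\sigma_i=0$.

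Put $\kappa=\xi/16$. Round the entries in row $i$ to multiples of $\kappa w_i/d$, obtaining $\widehat Y$. Each entry has $O(d/\xi)$ possible values, and

$$\|\widehat Y-Y\|\le\kappa,\qquad\|M^\top(\widehat Y-Y)\|\le\kappa\sqrt s.$$

Let $Y'=\widehat Y(\widehat Y^\top\widehat Y)^{-1/2}$. The singular values of $\widehat Y$ lie in $[1-\kappa,1+\kappa]$, so the right factor is within $2\kappa$ of the identity in spectral norm. Thus
$$\|M^\top(Y'-Y)\|\le\kappa\sqrt s+2\kappa(1+\kappa)\sqrt s\le4\kappa\sqrt s.$$
It follows that
$$\|M^\top(YY^\top-Y'Y'^\top)M\|_*\le4\kappa(2+4\kappa)s\le\xi s.$$

For every grid matrix $\widehat Y$ of full column rank, include in $\mathcal N(M,s)$ one orthonormal basis $Z'$ of the complement of its range. ∎

#### C.4.4 The dynamic program

Fix $0<\alpha\le1$ and put $\xi=(\alpha/(33h))^2$. Let $\mathcal S$ consist of $s_0=\omega/m$ and its successive doublings, up to the first one that is at least $4(k+1)m\omega$. Since $m\le2^{h+2}$, we have $|\mathcal S|=O(h+\log k)$.

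> **Algorithm 2** $\text{SmallHSS}(X,k,\alpha)$
>
> Build a table at each non-root node $v$, children first.
> 1. Enumerate all pairs of entries from the tables of the two children. At a leaf there is a single empty choice.
> 2. For each pair and each $s\in\mathcal S$, enumerate all $Z_v\in\mathcal N(J_v^\top S_v,s)$ and $\bar Z_v\in\mathcal N(\bar J_v^\top\bar S_v,s)$.
> 3. Discard the resulting partial solution if $\ell_v>2s$. Otherwise its *key* consists of $s$ and the entries of $W_v,\bar W_v$, rounded down to multiples of $\xi s/K^2$.
> 4. For each key, keep one partial solution of least inner cost.
>
> Return the cheapest solution formed from a pair of entries at the children of the root.

**Theorem C.8.** *Algorithm 2 returns a solution of cost at most $(1+\alpha)e^2$ in $N(hK/\alpha)^{O(K^2)}$ time.*

*Proof.* Start from an optimal solution, which exists by Lemma C.5. For $j=h,h-1,\dots,1$, we modify it so that every partial solution at depth $j$ is a table entry. We show that each stage increases the square root of the cost by at most $\alpha e/(3h)$. The cost then always remains at most
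$$(1+\alpha/3)^2e^2\le(1+\alpha)e^2\le2e^2.$$

Consider stage $j$. The partial solutions at depth $j+1$, if there are any, are already table entries. For each $v$ at depth $j$, Lemma C.6 and Corollary C.4 give $\ell_v\le4e^2\le\max\mathcal S$. Let $s_v$ be the smallest element of $\mathcal S$ that is at least $\ell_v$. Then $s_v\le2\ell_v+s_0$, and Lemma C.6 gives

$$\sum_{v\text{ at depth }j}s_v\le8e^2+\omega\le9e^2. \tag{6}$$

With $M=J_v^\top S_v$, the row deficit splits as

$$W_v=S_v^\top(I-J_vJ_v^\top)S_v+M^\top(I-Z_vZ_v^\top)M.$$

Both terms are positive semidefinite, so $\|(I-Z_vZ_v^\top)M\|^2\le s_v$. By Lemma C.7, some element of $\mathcal N(M,s_v)$ can replace $Z_v$ while changing $W_v$ by at most $\xi s_v$ in nuclear norm. The same holds for $\bar Z_v$.

The partial solution with these two replacements is enumerated by the algorithm. Its inner cost is $c_v$, and its loss is at most $(1+2\xi)s_v\le2s_v$. So it receives a key.

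The entry stored under that key has inner cost at most $c_v$. Equal keys imply that each deficit differs by at most $\xi s_v/K^2$ entrywise, and hence by at most $\xi s_v$ in nuclear norm.

Apply Lemma C.6 to these stored entries. By (6), $\delta\le4\xi\sum_vs_v\le36\xi e^2$. The square root of the cost therefore increases by at most
$$\sqrt{108\xi}\,e\le\alpha e/(3h),$$
as required. After stage $1$, the modified solution is one of those compared at the root.

**Running time.** The entries of a retained deficit have absolute value at most $2s$. A table therefore has at most $|\mathcal S|(K/\xi)^{O(K^2)}$ entries. Each net has $(K/\xi)^{O(K^2)}$ elements.

Store $U_v$, $V_v$, $c_v$ and pointers to the two child entries with each table entry. Using the factored sibling blocks, one candidate can be evaluated in $|I_v|\,\mathrm{poly}(h,K)$ time. Summing over $v$ proves the bound. ∎

## D Matrix-Vector Product Setting

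Let $N=2^hb$ with $b\le2k$, and use the bisection tree with leaves of size $b$. A matrix is *HODLR of rank $r$* if all its sibling blocks have rank at most $r$. Since $r\ge b$, this is the same class as the one obtained by stopping the recursion at blocks of order at most $r$.

**Theorem D.1** ([CKH+25]). *For $0<\beta<1$, one can use $O(r\beta^{-3}\log^4N)$ products with $A$ and $A^\top$, and $N\,\mathrm{poly}(r,1/\beta,\log N)$ further operations, to compute a factored HODLR matrix $H$ of rank $r$ with the following property. With probability at least $9/10$, the error $\|A-H\|$ is within a factor $1+\beta$ of the least error of any such matrix.*

**Theorem D.2.** *Guarantee (1) can be achieved with probability at least $9/10$ using $O(k\epsilon^{-8}\log^4N)$ products and $2^{\widetilde O(k^2/\epsilon^4)}N^{1+\nu}$ further operations, for every fixed $\nu>0$.*

*Proof.* The least squared HODLR error is $\sum_{(a,b)}\mathrm{tail}_r(A_{ab})$, which is at most $\mathrm{OPT}$. Theorem D.1 with $\beta=\eta^2/3$ therefore gives a matrix $H$ satisfying (2). Use it in Step 2 of Algorithm 1. No later step accesses $A$, so the proof of Theorem C.1 applies. ∎

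## E Extension to Tensor Trains and Tree Tensor Networks

### E.1 Definitions

Fix a binary tree whose $q$ leaves correspond to the modes of a tensor. For each non-root node $v$, let $X_{(v)}$ be the flattening whose rows are indexed by the modes below $v$. There are $m=2q-2$ such views.

Listed children first, these views are ordered. A matrix applied at a descendant of $v$ multiplies $X_{(v)}$ on the left, and one applied at a disjoint node multiplies it on the right. Given $1\le r_v\le k$, the set $\mathcal B$ consists of the tree networks with these ranks.

Tensor trains of rank $k$ are a special case. Take a path-like tree, give the prefixes rank $k$, and give the other leaves rank $k^2$. The last condition is automatic for a tensor train.

### E.2 Algorithm

**Theorem E.1.** *Let $A\in(\mathbb R^n)^{\otimes q}$ be given as a network on this tree with ranks at most $R$. A deterministic algorithm outputs $B\in\mathcal B$ with $\|A-B\|^2\le(1+\epsilon)e(A)^2$ in time $\mathrm{poly}(q,n,R)+(2qk/\epsilon)^{\mathrm{poly}(k/\epsilon)}$.*

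A tensor given by a list of nonzero entries has such a representation with $R=\mathrm{nnz}(A)$.

*Proof.* Apply Lemma C.3 to obtain an $\eta$-proxy $X$ whose ranks are at most $K$. By Lemma B.4, it suffices to find a $(1+\alpha)$-approximation for $X$ with $\alpha=\eta$. Write $e=e(X)$. If $\omega=0$, return $X$.

Define a single frame $U_v=J_vZ_v$ as before. At a leaf, $J_v$ is an orthonormal basis of the column space of $X_{(v)}$. At an internal node, now put $J_v=U_a\otimes U_b$. The matrix $Z_v$ has $\min(r_v,d_v)$ columns, and $d_v\le\max(K,k^2)$.

The output $B$ is the projection of $X$ onto the range of $U_a\otimes U_b$, where $a,b$ are the children of the root. It lies in $\mathcal B$. For any tensor, the column space of the flattening at a node lies in the tensor product of the column spaces at its children. The proof of Lemma C.5 therefore shows that some frame has cost $e^2$.

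Define $S_v$ and $W_v$ from $X_{(v)}$, and put $\ell_v=\operatorname{tr}W_v$. For any non-root $v$, the cost of a frame is

$$\gamma=\operatorname{tr}W_v+\|(I-\mathcal P)(U_v^\top X_{(v)})\|^2,$$

where the orthogonal projection $\mathcal P$ depends only on the coefficient matrices outside the subtree of $v$. In particular, $\ell_v\le\gamma$.

Suppose another partial solution at $v$ satisfies $\|W_v-W'_v\|_*\le\delta$. Rotate its top basis using Lemma B.2, and substitute it. The first term changes by at most $\delta$, and the square root of the second changes by at most $\sqrt\delta$. The new cost is at most $(\sqrt\gamma+\sqrt{2\delta})^2$. As before, the rotation can be absorbed at the parent.

Run Algorithm 2 with one frame, all inner costs equal to zero, and $\xi=(\alpha/(33m))^2$. In the existential argument, replace the partial solutions one node at a time, children first.

While the cost is at most $2e^2$, the smallest scale $s_v\in\mathcal S$ that is at least $\ell_v$ satisfies $s_v\le2\ell_v+s_0\le5e^2$. Moving to the net and then to the stored entry changes $W_v$ by at most $2\xi s_v\le10\xi e^2$. Each replacement therefore increases the square root of the cost by at most $\sqrt{20\xi}\,e\le\alpha e/(3m)$. After $m$ replacements, the cost is at most $(1+\alpha)e^2$.

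**Running time.** In the forward pass of Lemma C.3, orthogonalize the network toward the edge above $v$. Then $F_v$ comes from an SVD of order at most $R$, and applying it inserts a matrix on that edge. The range of $F_v$ lies in the tensor product of the ranges of $F_a$ and $F_b$. In the resulting nested eigenbases, the reverse pass inserts one diagonal matrix on each edge. Both passes take $\mathrm{poly}(q,n,R)$ time.

For the tables, write $S_v=(S_a\otimes S_b)Y_v$. The small matrices $Y_v$ and $S_v^\top S_v$ are computed from the cores of $X$. It suffices to store $U_v^\top S_v$ with each entry, because
$$J_v^\top S_v=\big((U_a^\top S_a)\otimes(U_b^\top S_b)\big)Y_v,\qquad W_v=S_v^\top S_v-(U_v^\top S_v)^\top(U_v^\top S_v).$$
The cost at the root is computed in the same way. All tables and nets have size $(qK/\epsilon)^{O(K^2+k^4)}$, which proves the bound. ∎

## References

- [AAI10] D. Aharonov, I. Arad, S. Irani. Efficient algorithm for approximating one-dimensional ground states. *Phys. Rev. A*, 2010.
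- [ABB+26] N. Amsel, Y. Baumann, P. Beckman, et al. Linear systems and eigenvalue problems: open questions from a Simons workshop. arXiv:2602.05394.
- [ACK+25] N. Amsel, T. Chen, F. D. Keles, D. Halikias, C. Musco, C. Musco, D. Persson. Quasi-optimal hierarchically semi-separable matrix approximation. arXiv, 2025.
- [CC26] C. Cedillo Vayson de Pradenne, J. Cotler. Proper agnostic learning of matrix product states and tree tensor networks. arXiv:2609.30148.
- [CDG+06] S. Chandrasekaran, P. Dewilde, M. Gu, W. Lyons, T. Pals. A fast solver for HSS representations via sparse matrices. *SIAM J. Matrix Anal. Appl.*, 2006.
- [CKH+25] T. Chen, F. D. Keles, D. Halikias, C. Musco, C. Musco, D. Persson. Near-optimal hierarchical matrix approximation from matrix-vector products. *SODA*, 2025.
- [Gra10] L. Grasedyck. Hierarchical singular value decomposition of tensors. *SIAM J. Matrix Anal. Appl.*, 2010.
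- [HMT11] N. Halko, P.-G. Martinsson, J. Tropp. Finding structure with randomness. *SIAM Review*, 2011.
- [Lib13] E. Liberty. Simple and deterministic matrix sketching. *KDD*, 2013.
- [LM24] J. Levitt, P.-G. Martinsson. Linear-complexity black-box randomized compression of rank-structured matrices. *SIAM J. Sci. Comput.*, 2024.
- [Mar11] P.-G. Martinsson. A fast randomized algorithm for computing a hierarchically semiseparable representation of a matrix. *SIAM J. Matrix Anal. Appl.*, 2011.
- [MWZ24] A. Mahankali, D. P. Woodruff, Z. Zhang. Near-linear time and fixed-parameter tractable algorithms for tensor decompositions. *ITCS*, 2024.
- [Ose11] I. Oseledets. Tensor-train decomposition. *SIAM J. Sci. Comput.*, 2011.
- [PS70] R. Powers, E. Størmer. Free states of the canonical anticommutation relations. *Comm. Math. Phys.*, 1970.
- [SC10] N. Schuch, J. I. Cirac. Matrix product state and mean-field solutions for one-dimensional systems can be found efficiently. *Phys. Rev. A*, 2010.
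- [SWZ17] Z. Song, D. P. Woodruff, P. Zhong. Relative error tensor low rank approximation. arXiv:1704.08246.
- [XCGL10] J. Xia, S. Chandrasekaran, M. Gu, X. S. Li. Fast algorithms for hierarchically semiseparable matrices. *Numer. Linear Algebra Appl.*, 2010.
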